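\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Zm}{\mathcal{Z}}
\newcommand{\Rk}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\mathrm{GL}}
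\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}

\begin{document}

\title{Small-set expansion in the finite groups of Lie type,\\ with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a finite simple group of Lie type, and consider a random walk on $S$ whose steps are drawn from a conjugation-invariant distribution $\nu$ on $S\setminus\{1\}$. We show that if one step from a random element of a set $A$ stays in $A$ with probability $\eta$, then there are a subgroup $H$ and a coset $xH$ with
\[
   \nu(H)\ge\delta \quad\text{and}\quad |A\cap xH|\ge\delta|H|, \qquad \delta=\exp\bigl(-O(\log^2(2/\eta))\bigr).
\]
The bound depends on neither the rank nor the field. This extends the Grassmann expansion theorem of Khot, Minzer and Safra to all Lie types and all conjugacy classes. We also prove a global hypercontractive inequality for all finite classical groups, starting from a new one-page proof for matrices. As consequences we obtain expansion theorems for polar spaces and for the $q$-analog of the multislice, as well as a Bonami Lemma and a Level-$d$ Inequality for the symplectic, unitary and orthogonal groups.
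\end{abstract}

\section{Introduction}

Take an invertible matrix over a finite field and multiply it by a random transvection. Which properties of the matrix have a fair chance of surviving? Having a prescribed first column does, and so does having a prescribed first row. Now ask the matrix to preserve a symplectic or quadratic form, or replace the transvections by some other conjugacy class. Does anything essentially new survive? This is the \emph{small-set expansion} problem for the groups of Lie type.

\paragraph{Conjugation-invariant walks.} Let $S$ be a finite group and let $\nu$ be a probability distribution on $S$ that is invariant under conjugation. A step of the associated Markov chain moves from $x$ to $x\bm g$, where $\bm g\sim\nu$. (Random variables are written in boldface.) A nonempty set $A\subseteq S$ has \emph{volume} $\vol(A)=|A|/|S|$ and \emph{expansion}
\[
   \Phi_\nu[A]=\Pr_{\bm x\sim A,\ \bm g\sim\nu}[\bm x\bm g\notin A].
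\]
We want to understand the sets whose expansion is noticeably less than $1$. The obvious ones come from subgroups: a coset $xH$ has $\Phi_\nu[xH]=1-\nu(H)$, however small its volume. More examples arise by taking unions of such cosets and thinning them at random. Our main theorem says that in a simple group of Lie type every non-expanding set is dense in a non-expanding coset.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $S$ be a finite simple group of Lie type, let $\nu$ be a conjugation-invariant probability distribution on $S\setminus\{1\}$, and let $A\subseteq S$ be nonempty with $\Phi_\nu[A]\le1-\eta$, where $\eta>0$. Then there are a subgroup $H\le S$ and an element $x\in S$ with
\[
   \nu(H)\ge\delta \quad\text{and}\quad |A\cap xH|\ge\delta|H|, \qquad\text{where } \delta=\exp\bigl(-C\ln^2(2/\eta)\bigr).
\]
\end{theorem}

\paragraph{Zooms in classical groups.} The substance of Theorem~\ref{thm:main} lies in the classical groups of large rank, and for these we can name the subgroups. Let $V=\F_q^n$ with $n\ge10$, and let $\Gamma$ be one of $\SL(V)$, $\Sp(V)$, $\SU(V)$, $\Omega(V)$. (In the unitary case $q$ is a square.) By a \emph{point} we mean a vector of $V$. If $\Gamma=\SL(V)$, covectors also count as points. If $\Gamma=\Sp(V)$ and $q$ is even, which we call the \emph{even symplectic case}, the quadratic forms that polarize to the symplectic form also count as points. A \emph{zoom of order at most $r$} is a nonempty set
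\[
   \Zm=\{x\in\Gamma: xp_1=p_1',\ \dots,\ xp_r=p_r'\},
\]
where the $p_i$ and $p_i'$ are points. In other words, it is a coset of the stabilizer of $r$ points. For $f\colon\Gamma\to\C$ we put
\[
   \|f\|_{(r)}=\max_{\Zm}\Bigl(\E_{\bm x\sim\Zm}|f(\bm x)|^2\Bigr)^{1/2},
\]
the maximum being over the zooms of order at most $r$. A set $A$ is \emph{$(r,\eps)$-global} if its density in each of these zooms is at most $\eps$. Finally, let $\K_gf(x)=\E f(x\bm g)$, where $\bm g$ is uniform on the conjugacy class $g^\Gamma$.

\begin{theorem}\label{thm:expansion}
There is an absolute constant $C$ such that for every integer $d\ge1$, every non-scalar $g\in\Gamma$, and every $(Cd,q^{-Cd^2})$-global set $A\subseteq\Gamma$,
\[
   \|\K_g1_A\|_2\le q^{-d}\|1_A\|_2 .
\]
In particular, a step from a random element of $A$ stays in $A$ with probability at most $q^{-d}$.
\end{theorem}

\paragraph{Hypercontractivity.} A \emph{$d$-junta} on $\Gamma$ is a function of $(xv_1,\dots,xv_d)$ for some fixed vectors $v_1,\dots,v_d$. A function has \emph{degree at most $d$} if it is a linear combination of $d$-juntas. The indicator of a zoom can have degree $1$ and volume about $q^{-n}$, so hypercontractivity in its usual form fails. The analytic counterpart of Theorem~\ref{thm:expansion} says that a low-degree function cannot concentrate on a set that is sparse in all zooms of low order.

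\begin{theorem}\label{thm:hyper}
Let $f,h\colon\Gamma\to\C$, where $h$ has degree at most $d$ and $d\ge1$. Then
\[
   \E\bigl[|f|\,|h|^2\bigr]\le q^{O(d^2)}\,\|f\|_{(5d)}\,\|h\|_2^2 ,
\]
with an absolute constant in the exponent. The same holds for the full linear, unitary and orthogonal groups.
\end{theorem}

\paragraph{On the sharpness of Theorems~\ref{thm:main} and~\ref{thm:expansion}.} The order $Cd$ is optimal up to the constant. Let $g$ be a transvection in $\SL(V)$, and let $A$ be the stabilizer of $d$ independent vectors. A step stays in $A$ with probability about $q^{-d}$. Yet $\vol(A)=O(q^{-dn})$, while a zoom of order less than $d$ has volume at least $q^{-(d-1)n}$, so $A$ has density $O(q^{-n})$ in every such zoom.

We do not know whether the density is optimal. A random set of volume $\eta$ shows that one cannot hope for a density much larger than $\eta$. It is plausible that $\delta=(\eta/2)^{O(1)}$ is the truth in Theorem~\ref{thm:main}, but we have not proved this. Our quasi-polynomial bound has the same shape as the bound of~\cite{EKL23} for matrices.

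\subsection{Applications}

The applications are stated precisely in Section~\ref{sec:applications}; here is an informal account.

Theorem~\ref{thm:expansion} passes to every set on which $\Gamma$ acts transitively. One such set is the \textbf{$q$-analog of the multislice}, consisting of all flags of subspaces of $V$ with prescribed dimensions. Another consists of the totally singular subspaces of a given dimension in a \textbf{polar space}. In both cases we show that a non-expanding family becomes dense after ``fixing $O(d)$ coordinates''. This means splitting $V=W\oplus W'$ with $\dim W=O(d)$, prescribing the part of the flag or subspace that lies in $W$, and leaving the part in $W'$ free. The even symplectic case has one further kind of example, which comes from quadrics.

We also get a \textbf{Covering Theorem}: almost all of the steps that stay in $A$ land in zooms in which $A$ is dense. Finally, Theorem~\ref{thm:hyper} gives a \textbf{Bonami Lemma} and a \textbf{Level-$d$ Inequality} for global functions on all finite classical groups.

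\subsection{Context and prior work}

\paragraph{The cube and the multislice.} On the Boolean cube, small-set expansion follows from Bonami's inequality~\cite{Bon70}. On slices and multislices it follows from the log-Sobolev inequalities of Lee and Yau~\cite{LY98} and of Filmus, O'Donnell and Wu~\cite{FOW22}. Salez~\cite{Sal21} later proved the sharp form predicted in~\cite{FOW22}. Filmus, O'Donnell and Wu viewed the multislice as a first step toward a longer list of domains: the symmetric group, bilinear forms, polar spaces, matrix groups, and the $q$-analog of the multislice. The present paper addresses the last three items on that list.

\paragraph{Global hypercontractivity.} When some small sets fail to expand, the aim is to show that they are all explained by restrictions. This was done for the Johnson graph in~\cite{KMMS18}, for product spaces in~\cite{KLLM24}, and for the symmetric group in~\cite{FKLM24,KL23}.

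\paragraph{The Grassmann graph and matrices.} Khot, Minzer and Safra~\cite{KMS23} proved that global sets in the Grassmann graph expand almost perfectly, which completed the proof of the $2$-to-$2$ Games Theorem. The statement can equally be made for matrices under rank-one noise~\cite{BKS19}. Ellis, Kindler and Lifshitz~\cite{EKL23} gave a simpler proof through a Bonami lemma for matrices, with constants $q^{O(d^2)}$. Their theorem has since been used for PCPs~\cite{MZ24} and in extremal combinatorics~\cite{KLS26}.

Our Proposition~\ref{prop:matrices} is a variant of their inequality, and the functions $h_{E,E'}$ in its proof are simplified versions of their generalized Laplacians. We do not claim the expansion theorem for matrices as new, only its short proof by M\"obius inversion.

\paragraph{The special linear group.} Evra, Kindler and Lifshitz~\cite{EvKL24} proved level-$d$ inequalities on $\SL_n(q)$ by regarding it as a dense subset of the space of all matrices. They used juntas to compare the notion of degree on the group, which is the tensor rank of Gurevich and Howe~\cite{GH21}, with the one on matrices. We borrow this idea in Section~\ref{sec:hyper}.

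\paragraph{The other classical groups.} A symplectic, unitary or orthogonal group has density $q^{-\Theta(n^2)}$ among all matrices, so that approach does not apply directly. To our knowledge, neither an expansion theorem of this kind nor a Bonami lemma has appeared for these groups or for polar spaces. We use instead Wall's version~\cite{Wal59} of the Cayley transform, $x\mapsto(1-x)^{-1}$. In every characteristic it identifies a constant fraction of the group with a constant fraction of an affine space of forms. It preserves the ranks of differences, and it turns zooms into affine subspaces. To dispose of the large conjugacy classes we quote the character bounds of Larsen and Tiep~\cite{LT24}.

\section{Preliminaries}

All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. Norms and inner products are taken with respect to uniform probability measures.

\subsection{Classical groups, and the results we quote}

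Throughout, $V=\F_q^n$ with $n\ge10$. The group $G$ is either $\GL(V)$ (the \emph{linear case}) or the isometry group of one of the following (the \emph{form cases}): a nondegenerate alternating form $\beta$; a nondegenerate Hermitian form $\beta$; or a quadratic form $Q$ whose polar form $\beta(u,v)=Q(u+v)-Q(u)-Q(v)$ is nondegenerate. The group $\Gamma$ is the corresponding subgroup $\SL(V)$, $\Sp(V)$, $\SU(V)$ or $\Omega(V)$, and $[G:\Gamma]\le q^2$. Every finite simple group of Lie type of large enough rank is isomorphic to some $\Gamma/Z(\Gamma)$.

Zooms and the norms $\|\cdot\|_{(r)}$ are defined for $G$ just as for $\Gamma$. Note that a single element is a zoom of order at most $n$. We extend functions on $\Gamma$ by zero to $G$. A two-sided translate of a zoom of $G$ is again a zoom of $G$, and it meets $\Gamma$ in a zoom of $\Gamma$ or not at all. Hence
\begin{equation}\label{eq:translate}
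   \|x\mapsto f(axb)\|_{(r)}\le\|f\|_{(r)} \qquad\text{for } f\colon\Gamma\to\C \text{ and } a,b\in G,
\end{equation}
where the norm on the left is taken in $G$.

The \emph{support} $\supp(g)$ is the codimension of the largest eigenspace of $g$ over $\overline{\F}_q$. Let
\[
   G^\circ=\{x\in G: 1-x\text{ is invertible}\}.
\]
We quote three results.
\begin{enumerate}
\item[(Q1)] (Landazuri--Seitz~\cite{LS74}.) Every nontrivial irreducible character of $\Gamma$ has degree at least $q^{n/4}$. For a simple group $S$ of Lie type and bounded rank, the degree is at least $|S|^{\Omega(1)}$. Considering the permutation character, we see that the same bounds hold for the size of a noncentral conjugacy class.
\item[(Q2)] (Larsen--Tiep~\cite[Thms.~5.5 and~A]{LT24}.) For an absolute $c>0$, the irreducible characters of $\Gamma$ satisfy $|\chi(g)|\le\chi(1)^{1-c\supp(g)/n}$. Those of any simple group $S$ of Lie type satisfy $|\chi(g)|\le\chi(1)^{1-c\log|g^S|/\log|S|}$.
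\item[(Q3)] (Rudvalis--Shinoda; put $k=0$ in~\cite[Thms.~2.1--2.5]{FS16}.) We have $|G^\circ|\ge|G|/10$.
\end{enumerate}
By (Q1) and (Q2) there is an absolute $c_0>0$ such that
\begin{equation}\label{eq:ratio}
   |\chi(g)|/\chi(1)\le q^{-c_0\supp(g)} \qquad\text{for all nontrivial irreducible characters $\chi$ of $\Gamma$.}
\end{equation}
Recall that $\K_g$ is a normal operator whose eigenvalues are the ratios $\chi(g)/\chi(1)$.

A \emph{splitting} is a decomposition $V=W\oplus W'$, required to be orthogonal in the form cases. We then write $G(W')$ for the subgroup of $G$ that fixes $W$ pointwise and preserves $W'$. We use Witt's extension theorem freely, together with the following standard facts~\cite{Tay92}. A subspace of dimension $k$ lies in a nondegenerate subspace of dimension at most $2k$. A nondegenerate space of dimension $k$ embeds isometrically in any nondegenerate space of the same kind of dimension at least $2k+2$. If $\dim W'\ge10$, then $G=\Gamma\cdot G(W')$. In the linear case we find splittings as follows.

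\begin{fact}\label{fact:split}
Let $U,T$ be subspaces of a finite-dimensional space, and let $(L_i)$ be a flag in it. The space has a decomposition $W\oplus W'$ with $U\subseteq W$, $W'\subseteq T$, $\dim W\le\dim U+\operatorname{codim}T$, and $L_i=(L_i\cap W)\oplus(L_i\cap W')$ for all $i$.
\end{fact}
\begin{proof}
A flag and a subspace always have a common adapted basis. So $T$ has a complement $W_1$ such that the flag splits along $W_1\oplus T$. Let $W=W_1+U$. For the same reason, $W\cap T$ has a complement $W'$ in $T$ such that the flag $(L_i\cap T)$ splits along $(W\cap T)\oplus W'$.
\end{proof}

\subsection{The Wall chart}

In the form cases let $X^*$ be the adjoint of $X\in\End(V)$ with respect to $\beta$. Define
\[
\M=\begin{cases}
\End(V) & \text{in the linear case,}\\
\{X: X+X^*=1\} & \text{in the symplectic and unitary cases,}\\
\{X: \beta(Xu,u)=Q(u)\text{ for all }u\} & \text{in the orthogonal case.}
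\end{cases}
\]
For invertible $X$, put $c(X)=1-X^{-1}$. Thus
\begin{equation}\label{eq:graph}
   Xu=v \iff c(X)v=v-u .
\end{equation}
Expanding $\beta(v-u,v'-u')$ or $Q(v-u)$ shows that in the form cases $c(X)$ is an isometry exactly when $X\in\M$. So in all cases $x\mapsto(1-x)^{-1}$ is a bijection from $G^\circ$ onto a subset $\M^\circ\subseteq\M$, and its inverse is $c$. If $x=c(X)$ and $x'=c(X')$, then
\begin{equation}\label{eq:resolvent}
   X'-X=X'(x'-x)X=X(x'-x)X'.
\end{equation}
For $F\colon G\to\C$, define $\wt F\colon\M\to\C$ to be $F\circ c$ on $\M^\circ$ and $0$ elsewhere.

The set $\M$ is a coset of an additive group $\M_0$. In the symplectic, unitary and orthogonal cases, the map $Y\mapsto\beta(Y\cdot,\cdot)$ identifies $\M_0$ with the symmetric, skew-Hermitian and alternating forms respectively, and each $Y\in\M_0$ has $Y^*=-Y$. So $\log_q|\M|$ is $n^2$, $n(n+1)/2$, $n^2/2$ or $n(n-1)/2$ in the four cases. The order formulas for $G$, together with (Q3), give
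\begin{equation}\label{eq:sizes}
   |\M|/4\le|G|\le10|\M^\circ| .
\end{equation}

Define an additive map $\sigma\colon\End(V)\to\M_0$ by $\sigma(B)=B$ in the linear case and $\sigma(B)=B-B^*$ in the form cases. Looking at Gram matrices, we see that $\sigma$ is onto, except in the even symplectic case. There its image consists of the alternating forms. The coset of this image through $X\in\M$ is then exactly the space $\M$ of the orthogonal group $\mathrm O(Q)\le G$, where $Q(u)=\beta(Xu,u)$; this $Q$ polarizes to $\beta$ because $X+X^*=1$. This is how quadratic forms come to be points.

Fix a nontrivial additive character $\psi$ of $\F_q$. The characters of a space of matrices are the functions $\chi_Y(B)=\psi(\tr(Y^\top B))$, and the \emph{degree} of $\chi_Y$ is $\rank Y$. The degree of a character $\chi$ of $\M_0$ is the degree of $\chi\circ\sigma$. A function on a matrix space, or on $\M$, has degree at most $d$ if it is a combination of characters of degree at most $d$. (For $\M$ we choose a base point; the choice does not matter.)

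\subsection{Three counting lemmas}

Take subspaces $E\le V$ and $E'\le V^*$ of dimensions $a$ and $b$, where $b=0$ in the form cases. Let $m_{a,b}$ be the number of $Y\in\M_0$ with $YE=0$ and $E'Y=0$. In the linear case $m_{a,b}=q^{(n-a)(n-b)}$. In the form cases it is the number of forms of the relevant kind on $V/E$. Either way it depends only on $a$ and $b$, and
\begin{equation}\label{eq:index}
   m_{a,b}\le q^{-k(n-k)}|\M|, \qquad k=a+b .
\end{equation}

\begin{lemma}\label{lem:zoomsize}
Let $U\le V$ and $U'\le V^*$ have dimensions $a$ and $b$, with $b=0$ in the form cases, and let $x_0\in G$. Then the zoom $\Zm=\{x\in G:(x-x_0)U=0,\ U'(x-x_0)=0\}$ has at most $10m_{a,b}$ elements.
\end{lemma}
\begin{proof}
By (Q3) and averaging, some translate $y\Zm$ has at least $|\Zm|/10$ elements in $G^\circ$. Fix one of them, $c(X)$, and let $c(X')$ be any other. By~\eqref{eq:resolvent}, $(X'-X)X^{-1}U=0$ and $U'y^{-1}X^{-1}(X'-X)=0$. This leaves at most $m_{a,b}$ possibilities for $X'$.
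\end{proof}

Let $\kappa=2$ in the linear case and $\kappa=1$ in the form cases. Let $\Rk_s$ be the set of elements of $\M_0$ of rank $s$.

\begin{lemma}\label{lem:class}
Let $s\ge1$. Then $|\Rk_s|\le q^{\kappa sn+s^2}$. If $g\in G$ has $\rank(g-1)=s$, then
\[
   q^{\kappa sn-O(s^2)}\le|g^\Gamma|\le|g^G|\le q^{\kappa sn+s^2}.
\]
\end{lemma}
\begin{proof}
A linear map of rank $s$ is specified by its image, its kernel, and an isomorphism between two $s$-dimensional spaces. In the form cases the kernel is the orthogonal complement of the image, both for elements of $\M_0$ and for $g-1$. This gives the upper bounds.

The centralizer of $g$ preserves $U=\im(g-1)$. In the linear case it also preserves the annihilator $U'$ of $\ker(g-1)$; otherwise let $U'=0$. So its order is at most $q^{2s^2}$ times the order of the pointwise stabilizer of $U$ and $U'$. By Lemma~\ref{lem:zoomsize}, \eqref{eq:sizes} and~\eqref{eq:index}, the latter is at most $40q^{-\kappa s(n-\kappa s)}|G|$. Now use $[G:\Gamma]\le q^2$.
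\end{proof}

\begin{lemma}\label{lem:meets}
Let $g\in G$ have $\rank(g-1)=s\ge1$, let $H\le G$ be the stabilizer of $r$ points, and suppose $n\ge2r+4s+10$. Then $|g^\Gamma\cap H|\ge q^{-O(rs+s^2)}|g^\Gamma|$.
\end{lemma}
\begin{proof}
There is a splitting $V=W\oplus W'$ with $\dim W\le2s$ such that $g$ preserves $W$ and fixes $W'$ pointwise. Since $G(W')$ centralizes $g$, we have $g^\Gamma=g^G$.

Suppose first that none of the points is a quadratic form. Then $H$ contains $G_1=G(V_1)$ for a splitting $V=V_0\oplus V_1$ with $\dim V_0\le2r$. We can embed $W$ in $V_1$, so $g$ is conjugate to some $g_1\in G_1$. Lemma~\ref{lem:class}, applied to $G_1$, gives $|g_1^{G_1}|\ge q^{\kappa s(n-2r)-O(s^2)}$. Comparing with the upper bound on $|g^G|$ finishes the proof.

Now suppose that one of the points is a quadratic form $Q$. Any other such point has the form $Q+\beta(\cdot,v)^2$ and can be replaced by the vector $v$. So $H$ contains $G_1=\mathrm O(Q|_{V_1})$, and the same argument works provided $g$ preserves some quadratic form polarizing to $\beta$. It does: $Q\circ g+Q=\ell^2$ for a covector $\ell$ that vanishes on $\ker(g-1)$, and if we write $\ell=\ell_1\circ(g-1)$ then $Q+\ell_1^2$ is $g$-invariant.
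\end{proof}

\section{Proving the main theorems}

All three theorems rest on the following inequality on the chart.

\begin{lemma}\label{lem:key}
Let $F\colon G\to\C$, and let $p\colon\M\to\C$ have degree at most $d$. Then
\[
   \E\bigl[|\wt F|\,|p|^2\bigr]\le4q^{5d^2}\,\|F\|_{(2d+1)}\,\|p\|_2^2 .
\]
\end{lemma}

We first prove the corresponding statement for matrices, and then push it forward by $\sigma$. After that we deduce the theorems in turn.

\subsection{Proving Lemma~\ref{lem:key}}

\subsubsection{The inequality for matrices}

For subspaces $E\le\F_q^{n_2}$ and $E'\le\F_q^{n_1}$, let
\[
   N_{E,E'}=\{B\in\F_q^{n_1\times n_2}: BE=0,\ B^\top E'=0\}.
\]
A \emph{matrix zoom} of order $\max(\dim E,\dim E')$ is a coset of $N_{E,E'}$. For a function on matrices, $\|f\|_{(r)}$ is defined using matrix zooms. The group $N_{E,E'}$ is itself a matrix space, namely that of the bilinear forms on $(\F_q^{n_1}/E')\times(\F_q^{n_2}/E)$. A matrix zoom of order $r'$ inside one of order $r$ is a matrix zoom of order at most $r+r'$.

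\begin{proposition}\label{prop:matrices}
Let $f,h\colon\F_q^{n_1\times n_2}\to\C$, where $f\ge0$ and $h$ has degree at most $d$. Then
\[
   \E\bigl[f\,|h|^2\bigr]\le q^{5d^2}\,\|f\|_{(d)}\,\|h\|_2^2 .
\]
\end{proposition}
\begin{proof}
We induct on $d$, for all $n_1,n_2$ at once. If $d=0$, then $h$ is constant and the claim is $\E f\le\|f\|_2$. Let $d\ge1$ and normalize so that $\|h\|_2=1$. Define
\[
   h_{E,E'}=\sum_{Y:\ E\subseteq\row Y,\ E'\subseteq\col Y}\wh h(Y)\chi_Y ,
\]
so that $h_{0,0}=h$. Let $\mu(E)=(-1)^kq^{\binom k2}$, with $k=\dim E$, be the M\"obius function of the subspace lattice. Thus $\sum_{E\le U}\mu(E)$ is $1$ if $U=0$ and is $0$ otherwise. Call $Y$ and $Y'$ \emph{disjoint} if $\row Y\cap\row Y'=0$ and $\col Y\cap\col Y'=0$. Expanding the squares gives
\begin{equation}\label{eq:mobius}
   \sum_{E,E'}\mu(E)\mu(E')\,|h_{E,E'}|^2=\sum_{Y,Y'\text{ disjoint}}\wh h(Y)\overline{\wh h(Y')}\,\chi_{Y-Y'} .
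\end{equation}
Call this function $\phi$. We bound $\phi$ using the right-hand side, and we bound the terms with $(E,E')\ne(0,0)$ by induction.

If $Y,Y'$ are disjoint and $Z=Y-Y'$, then $\row Z=\row Y\oplus\row Y'$ and $\col Z=\col Y\oplus\col Y'$. So $Y$ lies in $\col Z\otimes\row Z$, which has at most $q^{4d^2}$ elements. Hence each character occurs at most $q^{4d^2}$ times on the right of~\eqref{eq:mobius}. By Cauchy--Schwarz and Parseval, $\|\phi\|_2\le q^{2d^2}$, and so
\[
   |\E[f\phi]|\le q^{2d^2}\|f\|_2\le q^{2d^2}\|f\|_{(d)} .
\]

Now let $e=\max(\dim E,\dim E')\ge1$. We may assume $e\le d$, as otherwise $h_{E,E'}=0$. If $E\subseteq\row Y$, we can write $Y=\sum_{i\le\rank Y}u_iv_i^\top$ with the first $\dim E$ of the $v_i$ in $E$. These terms contribute nothing to $\chi_Y$ on $N_{E,E'}$. The same applies to $E'$. Therefore $h_{E,E'}$ has degree at most $d-e$ on each coset of $N_{E,E'}$. Applying the inductive hypothesis on each coset and averaging, we get
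\[
   \E\bigl[f\,|h_{E,E'}|^2\bigr]\le q^{5(d-e)^2}\,\|f\|_{(d)}\,\|h_{E,E'}\|_2^2 .
\]
A $k$-dimensional space has at least $q^{\binom k2}$ ordered bases. So if $\dim U\le d$, the sum of $|\mu(E)|$ over the $k$-dimensional subspaces $E\le U$ is at most $q^{kd}$. There are $2e+1$ pairs of dimensions with maximum $e$. Hence the sum of $|\mu(E)\mu(E')|\,\|h_{E,E'}\|_2^2$ over the pairs with a given $e$ is at most $(2e+1)q^{2ed}$.

Putting these bounds into~\eqref{eq:mobius}, and using $(d-e)^2\le d^2-ed$, we find that $\E[f|h|^2]$ is at most $\|f\|_{(d)}$ times
\[
   q^{2d^2}+\sum_{e=1}^d(2e+1)q^{2ed+5(d-e)^2}
   \le q^{5d^2}\Bigl(\frac18+\sum_{e\ge1}\frac{2e+1}{8^e}\Bigr)
   =q^{5d^2}\Bigl(\frac18+\frac{23}{49}\Bigr)<q^{5d^2}. \qedhere
\]
\end{proof}

\subsubsection{Completing the proof of Lemma~\ref{lem:key}}

For each $X_0\in\M$, the function $B\mapsto p(X_0+\sigma B)$ has degree at most $d$ on $\End(V)$. We apply Proposition~\ref{prop:matrices} to it, with the weight $B\mapsto|\wt F(X_0+\sigma B)|$, and average over $X_0$. It remains to show that the mean square of this weight on a matrix zoom of order at most $d$ is at most $10\|F\|_{(2d+1)}^2$.

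In the linear case, call each matrix zoom of order at most $d$ a \emph{cell}.

In the form cases, use $\beta$ to identify covectors with vectors. A matrix zoom of order at most $d$ is then a disjoint union of cosets of $N_E=\{B:BE=B^*E=0\}$, for some $E\le V$ of dimension at most $2d$. The map $B\mapsto X_0+\sigma B$ sends each of these cosets uniformly onto a coset of $\sigma(N_E)$, which we call a cell. We have
\[
   \sigma(N_E)=\{Y\in\im\sigma: YE=0\}.
\]
Indeed, let $Y=\sigma(B)$ vanish on $E$, and let $P$ be a projection with kernel $E$. Then $YP=Y$, and taking adjoints gives $P^*Y=Y$. So $Y=\sigma(P^*BP)$, and $P^*BP\in N_E$. The other inclusion is clear.

So in all cases it suffices to bound the mean square of $\wt F$ on a cell $z$. We may assume that $z$ contains some $X_1\in\M^\circ$. In the form cases all $X\in z$ agree on $E$. By~\eqref{eq:graph}, the elements $c(X)$ with $X\in z\cap\M^\circ$ all agree on $X_1E$. In the linear case they likewise agree on a space of vectors and a space of covectors, whose dimensions are those that define $z$. Thus they lie in a zoom $\Zm$ of order at most $2d$. Outside the even symplectic case $\im\sigma=\M_0$, and Lemma~\ref{lem:zoomsize} gives $|\Zm|\le10|z|$.

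In the even symplectic case, $z$ is a cell for the group $\mathrm O(Q)$, where $Q(u)=\beta(X_1u,u)$. So we may take $\Zm$ to be a zoom of $\mathrm O(Q)$, again with $|\Zm|\le10|z|$. It is a zoom of $G$ of order at most $2d+1$.

In every case $\E_z|\wt F|^2\le10\E_{\Zm}|F|^2\le10\|F\|_{(2d+1)}^2$, as required. \qed

\subsection{Deducing Theorem~\ref{thm:expansion} from Lemma~\ref{lem:key}}

On the chart, multiplication by a small conjugacy class is dominated by additive noise of low rank. The next lemma makes this precise.

\begin{lemma}\label{lem:noise}
There is an absolute constant $C_1$ such that the following holds. Let $F$ be the indicator of a $(2D+1,\eps)$-global subset of $G$ that is contained in $G^\circ$. Let $k\in\Gamma$ have $\rank(k-1)=t\ge1$. Then
\[
   \E_{\bm x\sim G,\ \bm k\sim k^\Gamma}\bigl[F(\bm x)F(\bm x\bm k)\bigr]\le q^{C_1t^2}\bigl(q^{-Dt/2}+q^{5D^2}\sqrt\eps\,\bigr)\|F\|_2^2 .
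\]
\end{lemma}
\begin{proof}
If $x$ and $xk'$ both lie in $G^\circ$, where $k'\in k^\Gamma$, then by~\eqref{eq:resolvent} their images in $\M$ differ by an element of $\Rk_t$. We may therefore assume that $\Rk_t\ne\emptyset$. The left-hand side is at most
\begin{equation}\label{eq:dominate}
   \frac{|\M|\,|\Rk_t|}{|G|\,|k^\Gamma|}\E_{\bm X\sim\M,\ \bm Y\sim\Rk_t}\bigl[\wt F(\bm X)\wt F(\bm X+\bm Y)\bigr],
\end{equation}
and the fraction is at most $q^{O(t^2)}$ by~\eqref{eq:sizes} and Lemma~\ref{lem:class}.

Let $\bm B,\bm B'$ be independent and uniform in $\End(V)$. Put $\bm\Delta=\bm B'\bm Y\bm B$ in the linear case and $\bm\Delta=\bm B^*\bm Y\bm B$ in the form cases. Then $\bm\Delta\in\M_0$. With probability at least $1/16$ both $\bm B$ and $\bm B'$ are invertible, and given this, $\bm\Delta$ is uniform on $\Rk_t$. Since $\wt F\ge0$, we may replace $\bm Y$ by $\bm\Delta$ in~\eqref{eq:dominate} at the cost of a factor $16$.

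We claim that $|\E\chi(\bm\Delta)|\le q^{-jt/2}$ for every character $\chi$ of $\M_0$ of degree $j$. Write $\chi(\sigma B)=\psi(\tr(ZB))$ with $\rank Z=j$, and fix $\bm Y=Y$. In the linear case, $\E\chi(\bm\Delta)=\Pr[Z\bm B'Y=0]=q^{-jt}$. In the form cases, $Y^*=-Y$ gives
\[
   (B+P)^*Y(B+P)-B^*YB=P^*YP+\sigma(P^*YB).
\]
So, with $\bm P$ uniform in $\End(V)$,
\[
   |\E\chi(\bm\Delta)|^2\le\E_{\bm P}\Bigl|\E_{\bm B}\psi\bigl(\tr(Z\bm P^*Y\bm B)\bigr)\Bigr|=\Pr[Z\bm P^*Y=0]=q^{-jt}.
\]
This proves the claim.

Let $p$ be the part of $\wt F$ of degree at most $D$. The claim gives
\[
   \E\bigl[\wt F(\bm X)\wt F(\bm X+\bm\Delta)\bigr]\le q^{-Dt/2}\|\wt F\|_2^2+\|p\|_2^2 .
\]
Since $\wt F$ is $\{0,1\}$-valued, Cauchy--Schwarz and Lemma~\ref{lem:key} give
\[
   \|p\|_2^4=|\langle\wt F,p\rangle|^2\le\|\wt F\|_2^2\,\E\bigl[\wt F\,|p|^2\bigr]\le4q^{5D^2}\sqrt\eps\,\|\wt F\|_2^2\,\|p\|_2^2 .
\]
Finally, $\|\wt F\|_2^2\le10\|F\|_2^2$ by~\eqref{eq:sizes}.
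\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Let $\eps=q^{-Cd^2}$ and $s=\supp(g)$. We may assume $A\ne\emptyset$. Then $n>Cd$, since single elements are zooms of order at most $n$. Also $\vol(A)\le\eps$.

If $s\ge(d+1)/c_0$, then~\eqref{eq:ratio} gives
\[
   \|\K_g1_A\|_2^2\le\vol(A)^2+q^{-2d-2}\vol(A)\le q^{-2d}\vol(A),
\]
provided $C\ge3$. So assume $s<(d+1)/c_0$.

We work on $G$, where $\K_g$ is defined by the same formula. This does not change the ratio of the two norms in the theorem. For $a\in G$, let $F_a(x)=1_A(ax)1_{G^\circ}(x)$. By~\eqref{eq:translate}, this is the indicator of a $(Cd,\eps)$-global subset of $G$. We have
\[
   1_A(y)=\frac{|G|}{|G^\circ|}\E_{\bm a\sim G}F_{\bm a}(\bm a^{-1}y),
\]
and $\K_g$ commutes with left translations. Hence $\|\K_g1_A\|_2^2\le100\E_{\bm a}\|\K_gF_{\bm a}\|_2^2$. Since $\|F_a\|_2\le\|1_A\|_2$, it suffices to prove for each $F=F_a$ that
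\begin{equation}\label{eq:goal}
   \|\K_gF\|_2^2\le\tfrac1{100}\,q^{-2d}\|F\|_2^2 .
\end{equation}

Let $\bm g_1,\bm g_2$ be independent and uniform on $g^\Gamma$, and let $\bm k=\bm g_1^{-1}\bm g_2$. Then $\|\K_gF\|_2^2=\E[F(\bm x)F(\bm x\bm k)]$. The law of $\bm k$ is a mixture of uniform distributions on conjugacy classes of $\Gamma$. The identity has weight $1/|g^\Gamma|$, which is at most $q^{-n/4}$ by (Q1). Also $\rank(\bm k-1)=\rank(\bm g_2-\bm g_1)\le2s$, because $\bm g_1$ and $\bm g_2$ are both within rank $s$ of the same scalar.

Apply Lemma~\ref{lem:noise} to each nonidentity class, with $D=\lceil4C_1s\rceil+4d+20$. Note that $D=O(d)$, with a constant that does not depend on $C$. So we may assume $Cd\ge2D+1$. For $1\le t\le2s$ we have $C_1t^2-Dt/2\le-2d-10$. Therefore
\[
   \|\K_gF\|_2^2\le\bigl(q^{-n/4}+q^{-2d-10}+q^{4C_1s^2+5D^2}\sqrt\eps\,\bigr)\|F\|_2^2 .
\]
If $C$ is large enough, each of the three terms is at most $q^{-2d}/1000$. This proves~\eqref{eq:goal}.
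\end{proof}

\subsection{Deducing Theorem~\ref{thm:main} from Theorem~\ref{thm:expansion}}

If $\vol(A)\ge\eta/4$, take $H=S$. So assume $\vol(A)<\eta/4$. Call a nonidentity conjugacy class \emph{heavy} if a step by a uniform element of it, from a uniform element of $A$, stays in $A$ with probability at least $\eta/2$. The heavy classes have total $\nu$-measure at least $\eta/2$. If $g$ lies in a heavy class, then some nontrivial irreducible character satisfies
\begin{equation}\label{eq:heavy}
   |\chi(g)|/\chi(1)\ge\eta/4 .
\end{equation}
If $S$ has bounded rank, then (Q1) and (Q2) bound this ratio by $|S|^{-\Omega(1)}$. So $|S|\le(4/\eta)^{O(1)}$, and again $H=S$ works, as $\vol(A)\ge1/|S|$.

Otherwise $S=\Gamma/Z(\Gamma)$. We replace $A$ by its preimage, and we lift each heavy class to a class of $\Gamma$. Let $d=\lceil\log_q(4/\eta)\rceil$. By~\eqref{eq:ratio} and~\eqref{eq:heavy}, every heavy class has support $O(d)$, and $q\le(4/\eta)^{O(1)}$. Hence
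\[
   q^{d^2}\le\exp\bigl(O(\ln^2(2/\eta))\bigr),
\]
and it suffices to find $H$ and $x$ with $\delta=q^{-O(d^2)}$. If $n=O(d)$, then $|S|\le q^{O(d^2)}$ and $H=S$ works once more. So we may assume that $n/d$ exceeds a large constant.

For $g$ in a heavy class, $\|\K_g1_A\|_2\ge(\eta/2)\|1_A\|_2>q^{-d}\|1_A\|_2$. By Theorem~\ref{thm:expansion}, the set $A$ has density at least $q^{-O(d^2)}$ in a coset $x(H_0\cap\Gamma)$, where $H_0\le G$ is the stabilizer of $O(d)$ points. Let $\Lambda$ be the group of scalars in $G$, and put $H_1=\Lambda H_0\cap\Gamma$. This group contains $Z(\Gamma)$, and it contains $H_0\cap\Gamma$ with index less than $q$. So $A$ has density at least $q^{-O(d^2)}$ in $xH_1$.

Let $g$ lie in any heavy class, and let $\lambda$ be the eigenvalue of its largest eigenspace. That eigenspace has dimension greater than $n/2$. So it is Galois-invariant and, in the form cases, not totally isotropic. It follows that $\lambda\in\Lambda$. Lemma~\ref{lem:meets}, applied to $\lambda^{-1}g$, shows that at least a $q^{-O(d^2)}$ fraction of $g^\Gamma$ lies in $H_1$. Thus $H=H_1/Z(\Gamma)$ has $\nu(H)\ge(\eta/2)q^{-O(d^2)}=q^{-O(d^2)}$. \qed

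\subsection{Deducing Theorem~\ref{thm:hyper} from Lemma~\ref{lem:key}}\label{sec:hyper}

The only property of $\Gamma$ that we use here is $[G:\Gamma]\le q^2$, so the proof also covers $G$ itself. If $d\ge n$, then $\|f\|_{(5d)}=\|f\|_\infty$ and there is nothing to prove. So assume $d<n$.

For $a,b\in G$ and $h\colon\Gamma\to\C$, let $R_{a,b}h=\wt F$, where $F(x)=h(axb)$. The map $R_{a,b}$ respects products. Write $\bm R=R_{\bm a,\bm b}$, with $\bm a,\bm b$ independent and uniform in $G$. Then the expected mean of $\bm Rh$ is $\theta\E[h]$, where
\[
   \theta=\frac{|\M^\circ|}{|\M|}\cdot\frac{|\Gamma|}{|G|}\in[q^{-O(1)},1].
\]
Let $\Pi$ be the orthogonal projection onto the functions of degree at most $2d$ on $\M$, and define an operator on $L^2(\Gamma)$ by
\[
   \mathrm J=\E[\bm R^*\Pi\bm R].
\]
It commutes with left and right translations. By Schur's Lemma, it is a scalar on each isotypic component of $L^2(\Gamma)$.

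\begin{lemma}\label{lem:junta}
Every $d$-junta $h$ satisfies $\langle\mathrm Jh,h\rangle\ge q^{-O(d^2)}\|h\|_2^2$.
\end{lemma}
\begin{proof}
Assume $\|h\|_2=1$. Write $h(x)=\varphi(xv)$, where $v\in V^d$ is an independent tuple and $\varphi\colon V^d\to\C$ vanishes off the orbit $\Gamma v$. Then $\sum|\varphi|^2=|\Gamma v|\le q^{dn}$. Fix $a,b\in G$, let $R=R_{a,b}$ and $w=bv$, and define
\[
   p(X)=\sum_{u\in V^d}\varphi\bigl(a(w-u)\bigr)\,\mathbf 1[Xu=w] \qquad (X\in\M).
\]
Each indicator here, pulled back by $B\mapsto X_0+\sigma B$, is constant on the cosets of some $N_{E,E'}$ with $\dim E,\dim E'\le d$. So $p$ has degree at most $2d$. By~\eqref{eq:graph}, $p(X)=\varphi(a\,c(X)\,bv)$ for $X\in\M^\circ$. Thus $p$ agrees with $Rh$ wherever $Rh\ne0$, and
\begin{equation}\label{eq:test}
   \|Rh\|_2^2=\langle Rh,p\rangle\le\|\Pi Rh\|_2\,\|p\|_2 .
\end{equation}
To bound $\|p\|_2$, we expand the square and use the AM--GM inequality:
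\[
   \|p\|_2^2\le\sum_u\bigl|\varphi\bigl(a(w-u)\bigr)\bigr|^2\sum_{u'}\Pr_{\bm X\sim\M}[\bm Xu=\bm Xu'=w].
\]
Only independent tuples $u$ contribute, because $w$ is independent. Given such a $u$ and $0\le e\le d$, there are at most $q^{en+2d^2}$ tuples $u'$ for which $u$ and $u'$ together span a space of dimension $d+e$. By~\eqref{eq:index}, each has probability at most $q^{-(d+e)(n-2d)}$. So the inner sum is at most $(d+1)q^{-dn+6d^2}$, and $\|p\|_2^2\le q^{O(d^2)}$.

Now~\eqref{eq:test} and Jensen's inequality give
\[
   \langle\mathrm Jh,h\rangle=\E\|\Pi\bm Rh\|_2^2\ge q^{-O(d^2)}\E\|\bm Rh\|_2^4\ge q^{-O(d^2)}\theta^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Being a junta means being invariant under right translation by a certain subgroup. So the projection of a $d$-junta onto an isotypic component is again a $d$-junta. It follows that $h$ lies in the sum of those components that contain a nonzero $d$-junta. On each of them $\mathrm J\ge q^{-O(d^2)}$, by Lemma~\ref{lem:junta}. Hence $h=\mathrm Jh_1$ for some $h_1$ with $\|h_1\|_2\le q^{O(d^2)}\|h\|_2$.

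We may assume $f\ge0$. Let $I=\E[f|h|^2]$. By Cauchy--Schwarz,
\[
   I=\langle fh,\mathrm Jh_1\rangle=\E\langle\bm Rf\cdot\bm Rh,\ \Pi\bm Rh_1\rangle
   \le\E\bigl[\bm Rf\,|\bm Rh|^2\bigr]^{1/2}\,\E\bigl[\bm Rf\,|\Pi\bm Rh_1|^2\bigr]^{1/2}.
\]
The first expectation on the right equals $\theta I\le I$. By Lemma~\ref{lem:key} and~\eqref{eq:translate}, the second is at most $4q^{20d^2}\|f\|_{(4d+1)}\|h_1\|_2^2$. Thus $I\le q^{O(d^2)}\|f\|_{(5d)}\|h\|_2^2$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Homogeneous spaces, and a Covering Theorem}

Let $\Gamma$ act transitively on a set $\X$. Fix a non-scalar $g\in\Gamma$, and consider the walk $\omega\mapsto\bm g\omega$ with $\bm g\sim g^\Gamma$. A \emph{zoom of order at most $r$} in $\X$ is an orbit of the stabilizer of $r$ points. Let $C$ be the constant of Theorem~\ref{thm:expansion}.

\begin{theorem}\label{thm:cover}
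Let $A\subseteq\X$ be nonempty and let $d\ge1$ be an integer. Let $A^\star$ be the union of the zooms of order at most $Cd$ in which $A$ has density greater than $q^{-Cd^2}$. Then
\[
   \Pr_{\bm\omega\sim A,\ \bm g\sim g^\Gamma}[\bm g\bm\omega\in A\setminus A^\star]\le q^{-d}.
\]
In particular, if $A$ has expansion less than $1-q^{-d}$, then such a zoom exists.
\end{theorem}
\begin{proof}
Fix $\omega_0\in\X$. Let $A_1$ and $A_0$ be the preimages of $A$ and $A\setminus A^\star$ under $x\mapsto x\omega_0$. A zoom of $\Gamma$ is a right coset of the stabilizer of the points $p_i'$, so it maps uniformly onto a zoom of $\X$. If that zoom has order at most $Cd$ and meets $A\setminus A^\star$, then $A$ has density at most $q^{-Cd^2}$ in it. So $A_0$ is $(Cd,q^{-Cd^2})$-global.

Since $x\bm g$ and $\bm gx$ have the same law, the probability in question is $\langle1_{A_1},\K_g1_{A_0}\rangle/\|1_{A_1}\|_2^2$. By Cauchy--Schwarz and Theorem~\ref{thm:expansion}, this is at most $q^{-d}$.
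\end{proof}

\subsection{The $q$-analog of the multislice, and polar spaces}

In the linear case, let $\X$ be the set of all flags in $V$ with given dimensions. In the form cases, let $\X$ be a $\Gamma$-orbit of totally singular subspaces (totally isotropic, in the symplectic and unitary cases). A \emph{restriction of order $r$} is a nonempty set
\[
   \{L_0\oplus L'\in\X: L'\text{ lies in }W'\},
\]
where $V=W\oplus W'$ is a splitting with $\dim W=r$, and $L_0$ is a fixed flag or subspace in $W$. Flags are added term by term, and the summands may have repeated terms. In the even symplectic case we also allow the extra requirement that $L'$ be totally singular for a fixed quadratic form polarizing to $\beta$.

\begin{corollary}\label{cor:polar}
If a nonempty $A\subseteq\X$ has expansion less than $1-q^{-d}$, then $A$ has density at least $q^{-O(d^2)}$ in some restriction of order $O(d)$.
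\end{corollary}
\begin{proof}
By Theorem~\ref{thm:cover}, the set $A$ has density greater than $q^{-Cd^2}$ in an orbit $HL$, where $H\le\Gamma$ is the stabilizer of $r\le Cd$ points. It is enough to find a restriction of order $O(d)$ inside $HL$. Its $H$-translates are then restrictions that cover $HL$ uniformly, and $A$ is dense in one of them. If $n=O(d)$ we can use the restriction $\{L\}$, so assume that $n/d$ is large.

We look for a splitting with $\dim W=O(d)$ such that $G(W')$ fixes the $r$ points and $L=(L\cap W)\oplus(L\cap W')$. The orbit of $L$ under $\Gamma\cap G(W')$ is then the restriction we want. In the linear case Fact~\ref{fact:split} provides the splitting, with $U$ the span of the vectors and $T$ the common kernel of the covectors.

In the form cases write $V=(L\oplus L^\vee)\perp V_0$, where $L^\vee$ is totally singular and dual to $L$. Let $U_1,U_2,U_0$ be the projections of the span of the vectors onto the three summands. By Fact~\ref{fact:split}, $L=L_1\oplus L_2$ with $U_1\subseteq L_1$, $L_2\subseteq U_2^\perp$ and $\dim L_1\le2r$. Let $W_0\le V_0$ be a nondegenerate subspace of dimension at most $2r$ that contains $U_0$. Then
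\[
   W=L_1\oplus(L^\vee\cap L_2^\perp)\oplus W_0
\]
is nondegenerate, has dimension at most $6r$, contains the vectors, and is orthogonal to $L_2$. So $W'=W^\perp$ works.

If some of the points are quadratic forms, keep one of them, $Q$, and replace the others by vectors as in Lemma~\ref{lem:meets}. On $L$ we have $Q=\beta(\cdot,v)^2$ for some vector $v$, which we add to the list. Then $Q$ vanishes on $L_2$, and we use the orbit of $L$ under $\mathrm O(Q|_{W'})\le H$.
\end{proof}

\subsection{Bonami Lemma and Level-$d$ Inequality on classical groups}

Let $f^{\le d}$ denote the orthogonal projection of $f\colon\Gamma\to\C$ onto the functions of degree at most $d$.

\begin{corollary}\label{cor:bonami}
Let $d\ge1$.
\begin{enumerate}
\item[(i)] If $f,h\colon\Gamma\to\C$ have degree at most $d$, then $\|fh\|_2\le q^{O(d^2)}\|f\|_{(10d)}\|h\|_2$. In particular,
\[
   \|h\|_4^4\le q^{O(d^2)}\,\|h\|_{(10d)}^2\,\|h\|_2^2 .
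\]
\item[(ii)] If $A\subseteq\Gamma$ is $(5d,\eps)$-global, then $\|1_A^{\le d}\|_2^2\le q^{O(d^2)}\sqrt\eps\,\vol(A)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), note that $fh$ has degree at most $2d$. Cauchy--Schwarz and two applications of Theorem~\ref{thm:hyper} give
\[
   \|fh\|_2^2\le\E\bigl[|f|\,|h|^2\bigr]^{1/2}\,\E\bigl[|f|\,|fh|^2\bigr]^{1/2}\le q^{O(d^2)}\,\|f\|_{(10d)}\,\|h\|_2\,\|fh\|_2 .
\]
For (ii), let $h=1_A^{\le d}$. Then
\[
   \|h\|_2^4=|\langle1_A,h\rangle|^2\le\vol(A)\E\bigl[1_A|h|^2\bigr]\le q^{O(d^2)}\sqrt\eps\,\vol(A)\,\|h\|_2^2 . \qedhere
\]
\end{proof}

\end{document}
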